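\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}

\title{$L^p$-distortion and compression of the Grigorchuk and Gupta--Sidki groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the first Grigorchuk group admits no bi-Lipschitz embedding into $L^1$. In fact its $L^1$-compression exponent is at most $3/4$. This follows from a Poincar\'e-type inequality for spinal branch groups, which bounds their $L^p$-compression from above, and the $L^p$-distortion of their finite quotients from below, for $1\leq p\leq 2$. For $p=2$ we construct embeddings that match the bound in many cases. In particular, for every prime $q\geq 5$, the Hilbert compression exponent of the Gupta--Sidki $q$-group is
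$$\frac{\log(3/2)}{\log 4}=0.292\ldots$$
\end{abstract}

\section{Introduction}

For a finite metric space $Y$, let $c_p(Y)$ be the infimum of $\|f\|_{Lip}\|f^{-1}\|_{Lip}$ over all injections $f$ of $Y$ into $L^p=L^p([0,1])$. For a finitely generated group $G$ with word length $|\cdot|$, the {\it compression exponent} $\alpha_p(G)$ of \cite{GK} is the supremum of those $\alpha\in[0,1]$ for which some Lipschitz map $f:G\rightarrow L^p$ satisfies
$$\|f(g)-f(h)\|_p\geq c\,|g^{-1}h|^{\alpha}-C\qquad(g,h\in G)$$
with constants $c,C>0$. If $G$ embeds bi-Lipschitzly into $L^p$, then $\alpha_p(G)=1$.

It is a basic problem to decide which groups embed bi-Lipschitzly into $L^1$. Free groups do, and so does the lamplighter group over $\mathbb{Z}$ \cite{NP}. The Heisenberg group does not \cite{CK}, nor does any group of polynomial growth that is not virtually abelian \cite{EGLNN}, nor the lamplighter group over $\mathbb{Z}^2$ \cite{ACC}. Bartholdi and Erschler \cite{BE} constructed groups of intermediate growth with arbitrarily poor embeddings. As far as we know, the problem was open for the original group of intermediate growth, the first Grigorchuk group $\mathfrak{G}$ \cite{Gri}. We solve it for a class of groups that contains $\mathfrak{G}$ and the Gupta--Sidki groups \cite{GS}.

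We need some notation. Let $X=\{0,\ldots,d-1\}$ with $d\geq 2$. Automorphisms of the tree of finite words over $X$ act on the right. The {\it section} $g_v$ of $g$ at a word $v$ is defined by $(vw)g=(vg)(wg_v)$, so that $(gh)_v=g_vh_{vg}$. An automorphism fixing $X^n$ pointwise is identified with the tuple $(g_v)_{v\in X^n}$. A permutation of $X$ is identified with the automorphism that changes only the first letter.

\begin{Def}\label{def}
A spinal branch group of degree $d$ and width $m\geq 1$ is a group $G=\langle A,B\rangle$ of tree automorphisms such that:
\begin{enumerate}
\item[(i)] $A$ is a transitive group of permutations of $X$, and $B$ is a finite group fixing $X$ pointwise;
\item[(ii)] $b\mapsto b_0$ is an automorphism of $B$, while $b\mapsto b_x$ maps $B$ onto $A$ for $m$ of the letters $x\neq 0$ and is trivial for the others;
\item[(iii)] $G$ has a subgroup $K$ of finite index with $K^X\subset K$, and all subgroups of finite index in $G$ have finite abelianization.
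\end{enumerate}
\end{Def}

By (i) and (ii), every element of $G$ is the section, at any given letter, of an element of $G$ fixing $X$ pointwise. Hence the normal closure of $K$ also satisfies (iii), and we assume that $K$ is normal. The groups $K_n=K^{X^n}$ are then normal in $G$. They decrease strictly, since $[K_n:K_{n+1}]=[K:K_1]^{d^n}$ and $1<[K:K_1]<\infty$.

Word length refers to the generating set $S=ABA$. Let $Y_n$ be the Cayley graph of $G/K_n$, so that $\log|Y_n|=\Theta(d^n)$. Let $u_A$ and $u_B$ be the uniform measures on $A$ and $B$, and let $(W_t)_{t\geq 0}$ be the random walk from the identity with step distribution $\mu=u_A*u_B*u_A$. Set
$$r=1+\frac{1}{m},\qquad \beta=\frac{1}{2}\left(1+\frac{\log d}{\log(dr)}\right)<1.$$
Finally, a function $\psi$ on $G$ is {\it of negative type} if $\psi(g)=\|g\cdot y-y\|^2$ for some affine isometric action of $G$ on a real Hilbert space and some point $y$. We can now state the main inequality.

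\begin{Thm}\label{main}
Let $G$ be a spinal branch group and let $\rho>r$. There is a constant $C$ such that, for every function $\psi$ of negative type on $G$ and every $n\geq 0$, some $g\in K_n\setminus K_{n+1}$ satisfies
$$\psi(g)\leq C\;\Ex\,\psi(W_t),\qquad\mbox{where } t=\lceil\rho^n\rceil.$$
\end{Thm}

The element $g$ has length $\Omega(2^n)$, while $W_t$ is typically much shorter. Comparing the two gives:

\begin{Cor}\label{upper}
Let $G$ be a spinal branch group, let $1\leq p\leq 2$, and put
$$\kappa_p=\min\left\{\beta,\frac{1}{p}\right\}\log_2 r<1.$$
Then $\alpha_p(G)\leq\kappa_p$, and $c_p(Y_n)=\Omega\big(2^{(1-\kappa_p-\varepsilon)n}\big)$ for every $\varepsilon>0$. In particular, $G$ does not embed bi-Lipschitzly into $L^1$.
\end{Cor}

Our first application answers the question above.

\begin{Prop}\label{grig}
The first Grigorchuk group satisfies $\alpha_1(\mathfrak{G})\leq\frac{3}{4}$, and its finite quotients satisfy $c_1(Y_n)\geq(\log|Y_n|)^{1/4-o(1)}$.
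\end{Prop}

The second application shows that Corollary \ref{upper} can be sharp. Let $q$ be an odd prime, let $X=\mathbb{Z}/q\mathbb{Z}$, and let $e=(e_1,\ldots,e_{q-1})$ be a non-zero vector over $\mathbb{Z}/q\mathbb{Z}$. The {\it GGS group} $G_e$ is generated by $a:x\mapsto x+1$ and $b=(b,a^{e_1},\ldots,a^{e_{q-1}})$. The Gupta--Sidki $q$-group is the case $e=(1,-1,0,\ldots,0)$.

\begin{Prop}\label{ggs}
Suppose that $e$ has $m$ non-zero entries, that $\sum_ie_i=0$, and that $e_j\neq 0=e_{q-j}$ for some $j$. Then
$$\alpha_2(G_e)=\frac{\log(1+1/m)}{\log 4}.$$
In particular, for $q\geq 5$ the Gupta--Sidki $q$-group has Hilbert compression exponent $\log(3/2)/\log 4$.
\end{Prop}

These groups are amenable. The existence of amenable groups with $\alpha_2<1/2$ was a question of Arzhantseva, Guba and Sapir \cite{AGS}, which Austin \cite{Aus} answered with a group built for the purpose. By Proposition \ref{ggs}, the groups of Gupta and Sidki were already examples.

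\medskip
Section 2 contains the proof of Theorem \ref{main}. In section 3 we estimate the lengths involved and deduce Corollary \ref{upper}. Embeddings are constructed in section 4. Propositions \ref{grig} and \ref{ggs} are proved in section 5, where we also list the cases that remain undecided. Section 6 compares our bounds with earlier ones.

\section{Proof of Theorem \ref{main}}

By an {\it action} we always mean an affine isometric action on a real Hilbert space $\Hi$, and we write $g\cdot y=\pi(g)y+c(g)$. For an action of $G$, the {\it energy} of a point is
$$\En(y)=\sum_{s\in S}\mu(s)\,\|s\cdot y-y\|^2.$$
Since $\mu$ has support $S$, we have $\|g\cdot y-y\|\leq C_0|g|\sqrt{\En(y)}$, where $C_0$ depends only on $\mu$.

The first lemma is a standard computation. It is the equivariant form of Markov type and cotype for Hilbert space (compare \cite{Bal,NP}).

\begin{Lem}\label{smooth}
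Consider an action of $G$, and put $\psi(g)=\|c(g)\|^2$ and $y_t=\Ex\,c(W_t)$. Then
$$t\,\En(y_t)\leq\Ex\,\psi(W_t)\leq t\,\En(0)\qquad\mbox{and}\qquad\|y_t\|^2\leq\Ex\,\psi(W_t).$$
\end{Lem}

{\bf Proof:} The last inequality is Jensen's. The operator $P=\pi(u_A)\pi(u_B)\pi(u_A)$ is positive, because $\pi(u_A)$ and $\pi(u_B)$ are orthogonal projections. The cocycle identity gives $y_t=\sum_{i<t}P^iy_1$. Therefore the sequence $\delta_j=\En(0)-2\langle y_1,y_j\rangle$ is non-increasing.

We have $\psi(gs)=\psi(g)+\psi(s)-2\langle c(g^{-1}),c(s)\rangle$, and $\mu$ is symmetric. Hence $\Ex\,\psi(W_t)=\sum_{j<t}\delta_j$. Expanding the square, we also find
$$\En(y)=\En(0)+2\langle(1-P)y,y\rangle-4\langle y_1,y\rangle.$$
As $(1-P)y_t=y_1-P^ty_1$, this gives $\En(y_t)=\delta_{2t}$. It remains to note that $t\delta_{2t}\leq\sum_{j<t}\delta_j\leq t\delta_0$.
\hfill$\square$

\medskip
Given an action of $K$ on $\Hi$, call a map $u:G\rightarrow\Hi$ {\it equivariant} if $u(kg)=k\cdot u(g)$ for all $k\in K$ and $g\in G$. Such a map is determined by its values on a transversal $T$ of $K$ in $G$, and these values are arbitrary. With the squared distance $\frac{1}{|T|}\sum_{\tau\in T}\|u(\tau)-u'(\tau)\|^2$, the equivariant maps form an affine Hilbert space. The group $G$ acts on it by $(h\cdot u)(g)=u(gh)$. This is the {\it induced action}, and its energy is
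$$\En(u)=\frac{1}{|T|}\sum_{\tau\in T}\sum_{s\in S}\mu(s)\,\|u(\tau s)-u(\tau)\|^2.$$

\begin{Lem}\label{diffusive}
Given an action of $K$, let $e$ be the infimum of the energies of equivariant maps. For every equivariant $u$ and every $\eta>0$ there is $C$ such that
$$\Ex\,\|u(sW_Ns')\|^2\geq(e-\eta)N-C\qquad(N\geq 0,\ s,s'\in S).$$
\end{Lem}

{\bf Proof:} Let $0<\delta<1$. The walk induced on $G/K$ is irreducible and aperiodic. So there is $j$ such that, for all $s\in S$, the law of $KsW_j$ is at least $1-\delta$ times the uniform law. The quantity $\|u(gh)-u(g)\|$ depends only on $Kg$ and $h$. For $N\geq j$, Lemma \ref{smooth} applied to the induced action therefore gives
$$\Ex\,\|u(sW_N)-u(sW_j)\|^2\geq(1-\delta)\,\Ex\,\|W_{N-j}\cdot u-u\|^2\geq(1-\delta)(N-j)e.$$
Since $u$ is Lipschitz, $\|u(sW_Ns')\|$ differs from $\|u(sW_N)-u(sW_j)\|$ by at most a constant independent of $N$. The claim follows on taking $\delta$ small.
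\hfill$\square$

\medskip
Next, each section of the walk is a slower copy of the walk. This idea goes back to Bartholdi--Vir\'ag \cite{BV} and Kaimanovich \cite{Kai}. For walks that alternate between two finite groups, it was used by Brieussel \cite{Bri} and by Amir--Vir\'ag \cite{AV}.

\begin{Lem}\label{section}
For $x\in X$ and $t\geq 1$, one can write $(W_t)_x=sZs'$ with random $s,s'\in S$ and $Z\in G$, in such a way that the following holds for some random integer $0\leq N\leq t$. Conditionally on $(N,s,s')$, the law of $Z$ is $\mu^{*N}$, and
$$\left|\Ex N-\frac{t}{dr}\right|\leq 2.$$
\end{Lem}

{\bf Proof:} Realize $W_t$ as $a_0b_1a_1\cdots b_ta_t$, with independent uniform $a_i\in A$ and $b_i\in B$. The letters $\xi_i=xa_0\cdots a_{i-1}$ are independent, uniform in $X$, and independent of the $b_i$. Moreover
$$(W_t)_x=(b_1)_{\xi_1}\cdots(b_t)_{\xi_t}.$$
Condition on the $\xi_i$. The factors are then independent. Each is uniform in $B$ (for one value of $\xi_i$), uniform in $A$ (for $m$ values), or trivial. Delete the factors of the third kind, and multiply together consecutive factors of the same kind. We obtain an alternating product of independent uniform elements of $A$ and $B$. Let $L$ be the number of its factors of kind $B$, and put $N=\max\{L-2,0\}$.

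If $L\geq 3$, let $s$ be the part of the product up to and including the first $B$-factor, let $s'$ be the part starting at the last $B$-factor, and let $Z$ be the part in between. If $L\leq 2$, the product lies in $S^2$ and we take $Z=1$.

An index $i$ begins a new $B$-factor when $\xi_i=0$ and the previous undeleted factor, if there is one, is of kind $A$. Hence
$$\Ex L=\sum_{i=1}^t\frac{1}{d}\left(\frac{m}{m+1}+\frac{1}{m+1}\Big(1-\frac{m+1}{d}\Big)^{i-1}\right),$$
which lies between $t/(dr)$ and $t/(dr)+1$.
\hfill$\square$

\medskip
Let $\iota_x:K\rightarrow K_1$ be the inclusion as the $x$-th coordinate. Given an action of $G$, call a map {\it $x$-equivariant} if it is equivariant for the action of $K$ through $\iota_x$. The next proposition says that going down one level of the tree multiplies the energy by at most $r$. Its proof uses Shalom's splitting of cocycles over direct products \cite{Sha}.

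\begin{Prop}\label{descent}
For every action of $G$, every point $y$ and every $\eta>0$, there are $x\in X$ and an $x$-equivariant map $u$ with $\En(u)\leq r\,\En(y)+\eta$.
\end{Prop}

{\bf Proof:} We may assume that $y=0$. Let $H_x=\prod_{x'\neq x}\iota_{x'}(K)$. Let $P_x$ and $P_*$ be the orthogonal projections onto the vectors fixed by $\pi(H_x)$ and by $\pi(K_1)$ respectively. These projections commute with $\pi(K_1)$, and $P_xP_{x'}=P_*$ for $x\neq x'$. So the projections $P_x-P_*$ are pairwise orthogonal.

The restriction of $P_xc$ to $H_x$, and that of $P_*c$ to $K_1$, are homomorphisms to a real vector space. They vanish because $K$ has finite abelianization. For $k=(k_x)\in K_1$ we thus have $(P_x-P_*)c(k)=P_xc(\iota_xk_x)$, and so
\begin{equation}\label{bessel}
\sum_{x\in X}\|P_xc(\iota_xk_x)\|^2\leq\|c(k)\|^2.
\end{equation}

The action of $K$ through $\iota_x$ projects to an action on $P_x\Hi$. Let $e_x$ be the infimum of the energies of equivariant maps for this projected action. One such map is given by $w_x(k\tau)=P_xc(\iota_xk)$ for $k\in K$ and $\tau\in T$.

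For $g\in G$, write $g_x=k_x\tau_x$ with $k_x\in K$ and $\tau_x\in T$. Then $g=k\hat g$, where $k=(k_x)\in K_1$ and all first-level sections of $\hat g\in G$ lie in $T$. Only finitely many $\hat g$ occur, so (\ref{bessel}) gives
$$\Big(\sum_{x\in X}\|w_x(g_x)\|^2\Big)^{1/2}\leq\|c(g)\|+C$$
with $C$ independent of $g$. Take $g=W_t$, square, and take expectations. By Lemma \ref{smooth}, the right-hand side becomes at most $t\,\En(0)+o(t)$. By Lemmas \ref{diffusive} and \ref{section}, the left-hand side becomes at least $\frac{t}{dr}\sum_xe_x-o(t)$. Hence $e_x\leq r\,\En(0)$ for some $x$.

It remains to remove the projection. Choose an equivariant map $w$ into $P_x\Hi$ with $\En(w)<e_x+\eta$. Let $u_0$ be the $x$-equivariant map into $\Hi$ that agrees with $w$ on $T$, so that $P_xu_0=w$. The group $H_x$ commutes with $\iota_x(K)$. So, for every finitely supported probability measure $\nu$ on $H_x$, the map
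$$u(g)=\sum_{h\in H_x}\nu(h)\,h\cdot u_0(g)$$
is again $x$-equivariant. Its increments are $u(\tau s)-u(\tau)=\pi(\nu)(u_0(\tau s)-u_0(\tau))$. The closed convex hull of an orbit of an orthogonal representation contains the projection of that orbit onto the fixed vectors. Applying this in $\Hi^{T\times S}$, we can choose $\nu$ so that all these increments are arbitrarily close to those of $w$. Then $\En(u)<e_x+\eta$.
\hfill$\square$

\medskip
To iterate, we need $u$ to take its values near $y$. This comes from compactness.

\begin{Prop}\label{uniform}
For $\rho>r$ there is $R$ with the following property. For every action of $G$ and every point $y$, there are $x\in X$ and an $x$-equivariant map $u$ such that
$$\En(u)\leq\rho\,\En(y)\qquad\mbox{and}\qquad\max_{\tau\in T}\|u(\tau)-y\|\leq R\sqrt{\En(y)}.$$
\end{Prop}

{\bf Proof:} If $\En(y)=0$, the constant map $u=y$ works. Suppose that, for each integer $R$, the statement fails for some action on a space $\Hi_R$. Normalize these actions so that $y=0$ and $\En(0)=1$. Their cocycles are bounded by $C_0|g|$, so they define an action on an ultraproduct of the $\Hi_R$, again with $\En(0)=1$.

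Proposition \ref{descent} gives an $x$-equivariant map $u$ into the ultraproduct with $\En(u)<\rho$. For each $\tau\in T$, represent $u(\tau)$ by a bounded sequence $(u_R(\tau))_R$, and extend each $u_R$ to an $x$-equivariant map. The energy is a finite sum of squared norms, so $\En(u_R)$ tends to $\En(u)$ along the ultrafilter. For some large $R$, the map $u_R$ then satisfies both inequalities, a contradiction.
\hfill$\square$

\medskip
{\bf Proof of Theorem \ref{main}:} Fix $k_0\in K\setminus K_1$. Define $D_0=C_0|k_0|$ and $D_{n+1}=\sqrt{\rho}\,D_n+2R$, so that $D_n=O(\rho^{n/2})$. We claim that, for every action of $G$ and every point $y$, some $g\in K_n\setminus K_{n+1}$ satisfies
\begin{equation}\label{poincare}
\|g\cdot y-y\|\leq D_n\sqrt{\En(y)}.
\end{equation}
For $n=0$, take $g=k_0$. Assume the claim for $n$, and let $x$ and $u$ be given by Proposition \ref{uniform}. Applying the claim to the induced action and the point $u$, we find $h\in K_n\setminus K_{n+1}$ with $\|h\cdot u-u\|\leq D_n\sqrt{\rho\,\En(y)}$. So some $\tau\in T$ satisfies
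$$\|u(\tau h)-u(\tau)\|\leq D_n\sqrt{\rho\,\En(y)}.$$
The element $g=\iota_x(\tau h\tau^{-1})$ lies in $K_{n+1}\setminus K_{n+2}$, and $u(\tau h)=g\cdot u(\tau)$. Since $\|u(\tau)-y\|\leq R\sqrt{\En(y)}$, we obtain (\ref{poincare}) for $n+1$.

Now write $\psi(g)=\|c(g)\|^2$, and apply (\ref{poincare}) at the point $y_t$ of Lemma \ref{smooth}, with $t=\lceil\rho^n\rceil$. This gives
$$\sqrt{\psi(g)}\leq D_n\sqrt{\En(y_t)}+2\|y_t\|\leq\Big(\frac{D_n}{\sqrt{t}}+2\Big)\sqrt{\Ex\,\psi(W_t)},$$
and $D_n/\sqrt{t}$ is bounded.
\hfill$\square$

\section{Estimates on word lengths}

The two estimates in this section are known for many groups of this kind, see \cite{BGS} and \cite{Bri}. We prove them in our setting.

\begin{Lem}\label{long}
For $g\in G$ and $x\in X$, we have $|g_x|\leq\lceil|g|/2\rceil$. There is $n_0$ such that every non-trivial $g\in K_n$ satisfies $|g|\geq 2^{n-n_0}$.
\end{Lem}

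{\bf Proof:} Write $g=a_0b_1a_1\cdots b_\ell a_\ell$ with $\ell=|g|$. Then $g_x$ is a product of $\ell$ elements of $A\cup B$. After multiplying together adjacent elements of $B$, at most $\lceil\ell/2\rceil$ of them remain. This proves the first claim.

Choose $n_0$ such that no non-trivial element of $S$ fixes $X^{n_0}$ pointwise. Suppose that $n\geq n_0$, that $g\in K_n$, and that $|g|\leq 2^{n-n_0}$. The sections of $g$ at level $n-n_0$ lie in $S$ and fix $X^{n_0}$ pointwise. So they are trivial, and $g=1$.
\hfill$\square$

\begin{Lem}\label{speed}
The group $G$ is amenable, and $\Ex\,|W_t|^2=O(t^{2\beta})$.
\end{Lem}

{\bf Proof:} Let $h(t)$ be the entropy of $W_t$, interpolated linearly between integers. This function is non-decreasing and concave, with $h(0)=0$ \cite{KV}. An element of $G$ is determined by its permutation of $X$ and its $d$ sections. So Lemma \ref{section} and concavity give, for integers $t\geq 1$,
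$$h(t)\leq\log|A|+d\Big(2\log|S|+\log(t+1)+h\Big(\frac{t}{dr}+2\Big)\Big).$$
Since $h$ is Lipschitz, we get $h(t)\leq d\,h(t/(dr))+C\log(t+2)$ for all real $t\geq 1$. Iterating,
$$h\big((dr)^j\big)\leq d^j\Big(h(1)+C\sum_{i\geq 1}d^{-i}\log\big((dr)^i+2\big)\Big)=O(d^j).$$
Thus $h(t)=O(t^{2\beta-1})$. In particular $h(t)=o(t)$, which implies amenability \cite{KV}.

The Varopoulos--Carne inequality \cite{Car} states that $\mu^{*t}(g)\leq 2\exp(-|g|^2/2t)$. Taking logarithms and averaging with respect to $\mu^{*t}$, we obtain $\Ex\,|W_t|^2\leq 2t(h(t)+\log 2)$.
\hfill$\square$

\medskip
{\bf Proof of Corollary \ref{upper}:} Let $f:G\rightarrow L^p$ be 1-Lipschitz, and let $\mathfrak{m}$ be a right-invariant mean on $G$. Following Gromov's averaging argument (see \cite{CTV}), put
$$\psi(g)=\int_G\|f(z)-f(zg)\|_p^p\,d\mathfrak{m}(z).$$
For $1\leq p\leq 2$, the kernel $\|v-w\|_p^p$ is conditionally negative definite on $L^p$, by Schoenberg's theorem. So $\psi(g^{-1}h)$ is a conditionally negative definite kernel on $G$, which means that $\psi$ is of negative type. Also $\psi(g)\leq|g|^p$.

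Lemma \ref{smooth} gives $\Ex\,\psi(W_t)\leq t$, and Lemma \ref{speed} gives $\Ex\,\psi(W_t)=O(t^{p\beta})$. Fix $\varepsilon>0$, and apply Theorem \ref{main} with $\rho$ close to $r$. We find elements $g_n\in K_n\setminus K_{n+1}$ such that
\begin{equation}\label{small}
\psi(g_n)^{1/p}\leq C_\varepsilon\,2^{(\kappa_p+\varepsilon)n},
\end{equation}
where $C_\varepsilon$ depends neither on $n$ nor on $f$.

If $\|f(g)-f(h)\|_p\geq c|g^{-1}h|^\alpha-C$ for all $g$ and $h$, then Lemma \ref{long} gives $\psi(g_n)^{1/p}\geq c\,2^{(n-n_0)\alpha}-C$. Letting $n\rightarrow\infty$ in (\ref{small}), we get $\alpha\leq\kappa_p+\varepsilon$.

Suppose instead that $f$ is the lift of a 1-Lipschitz injection of $Y_{n+1}$ whose inverse is $D$-Lipschitz. Every element of the coset $g_nK_{n+1}$ is a non-trivial element of $K_n$. So the image of $g_n$ in $Y_{n+1}$ has length at least $2^{n-n_0}$, and $\psi(g_n)^{1/p}\geq 2^{n-n_0}/D$. The bound on $D$ follows from (\ref{small}).
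\hfill$\square$

\section{Lower bounds for compression}

We now go up the tree instead of down. Each step divides the energy by almost $r$.

\begin{Prop}\label{lower}
Let $G$ be a spinal branch group. Suppose that $\Lambda\geq 2$ and $C_1\geq 0$ satisfy
\begin{equation}\label{lift}
|\iota_xk|\leq\Lambda|k|+C_1\qquad(k\in K,\ x\in X).
\end{equation}
Then $\alpha_p(G)\geq\dfrac{\log r}{2\log\Lambda}$ for all $1\leq p<\infty$.
\end{Prop}

Such constants always exist, because $K$ is finitely generated and undistorted in $G$, and $\iota_x$ is a homomorphism.

\medskip
{\bf Proof:} Since $L^2$ embeds isometrically into $L^p$, it suffices to treat $p=2$. Fix $1<\rho_0<\rho<r$. For a function $\psi$ of negative type, write $\En(\psi)=\sum_s\mu(s)\psi(s)$, and define
$$\tilde\psi(g)=\sum_{x\in X}\psi(g_x).$$
As $\tilde\psi(g^{-1}h)=\sum_x\psi(g_x^{-1}h_x)$, the function $\tilde\psi$ is of negative type. By Lemmas \ref{smooth} and \ref{section},
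$$\Ex\,\tilde\psi(W_t)\leq d\Big(\sqrt{\tfrac{t}{dr}+2}+2C_0\Big)^2\En(\psi).$$
Fix $t$, independent of $\psi$, so large that the right-hand side is at most $t\,\En(\psi)/\rho$. In an action defining $\tilde\psi$, move the base point to $y_t$. By Lemma \ref{smooth}, this produces a function $\psi^+$ of negative type with
\begin{equation}\label{plus}
\En(\psi^+)\leq\En(\psi)/\rho\qquad\mbox{and}\qquad\sqrt{\psi^+}\geq\sqrt{\tilde\psi}-2\sqrt{t\,\En(\psi)}.
\end{equation}

Being amenable, $G$ carries a proper function $\psi_0$ of negative type \cite{BCV}. Normalize it so that $\En(\psi_0)=1$, and define $\psi_{n+1}=\psi_n^+$. Then $\En(\psi_n)\leq\rho^{-n}$. Put
$$\theta_n=1+2\sqrt{t}\sum_{i\geq n}\rho^{-i/2},$$
and choose an integer $M\geq 1$ such that $\psi_0(g)\geq\theta_0^2$ whenever $|g|>M$. Let $N_n(g)$ be the number of $v\in X^n$ with $|g_v|>M$. We claim that
$$\psi_n(g)\geq\theta_n^2\,N_n(g).$$
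This holds for $n=0$. If it holds for $n$, then $\tilde\psi_n\geq\theta_n^2N_{n+1}$. When $N_{n+1}(g)\geq 1$, (\ref{plus}) gives
$$\sqrt{\psi_{n+1}(g)}\geq\theta_n\sqrt{N_{n+1}(g)}-2\sqrt{t}\,\rho^{-n/2}\geq\theta_{n+1}\sqrt{N_{n+1}(g)},$$
and when $N_{n+1}(g)=0$ there is nothing to prove.

The function $\Psi=\sum_n\rho_0^n\psi_n$ has $\En(\Psi)<\infty$. It is therefore finite and of negative type, and the corresponding orbit map is Lipschitz. Put $Q(g)=\sum_n\Lambda^nN_n(g)$, which is a finite sum by Lemma \ref{long}, and let $\sigma=\log\rho_0/\log\Lambda<1$. Since $s\mapsto s^\sigma$ is subadditive,
\begin{equation}\label{Q}
\Psi(g)\geq\sum_n\rho_0^nN_n(g)\geq Q(g)^\sigma.
\end{equation}

Finally we compare $Q(g)$ with $|g|$. Write $g=k\hat g$ as in the proof of Proposition \ref{descent}. Then (\ref{lift}) gives $|g|\leq\Lambda\sum_x|g_x|+C_2$ for some constant $C_2$. We claim that
$$|g|\leq M+C_3\,Q(g),\qquad\mbox{where } C_3=d\Lambda M+C_2.$$
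This is clear if $|g|\leq M$. If $|g|>M$, then $Q(g)=1+\Lambda\sum_xQ(g_x)$, and $|g_x|<|g|$ for all $x$. So the claim follows by induction on $|g|$. Together with (\ref{Q}), it shows that $\alpha_2(G)\geq\sigma/2$. Now let $\rho_0\rightarrow r$.
\hfill$\square$

\section{Applications}

A finitely generated torsion group has finite abelianization. So the last requirement in Definition \ref{def} is automatic for torsion groups.

\subsection{The first Grigorchuk group}

Here $d=2$, and $A$ is generated by the transposition $a$. After exchanging the two letters in the usual definition, $B$ is the Klein four-group with non-trivial elements
$$\mathsf{b}=(\mathsf{c},a),\qquad\mathsf{c}=(\mathsf{d},a),\qquad\mathsf{d}=(\mathsf{b},1).$$
So (i) and (ii) hold with $m=1$. The group $\mathfrak{G}$ is a torsion group \cite{Gri}. The normal closure $K$ of $[a,\mathsf{b}]$ has index $16$ and contains $K\times K$ (see \cite{BGS}).

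We have $r=2$ and $\beta=3/4$, whence $\kappa_1=3/4$. Since $\log|Y_n|=\Theta(2^n)$, Proposition \ref{grig} follows from Corollary \ref{upper}.
\hfill$\square$

\subsection{GGS groups}

With $A=\langle a\rangle$ and $B=\langle b\rangle$, the group $G_e$ satisfies (i) and (ii). Its degree is $q$, and its width $m$ is the number of non-zero entries of $e$. Assume that $\sum_ie_i=0$. Then $G_e$ is a torsion group \cite{GS,Vov}, and $e$ is not a constant vector. For non-constant $e$, the third term $K$ of the lower central series contains $K^X$ \cite{FZ}. It has finite index, since $G_e/K$ is nilpotent and generated by two elements of finite order.

So $G_e$ is a spinal branch group, and Corollary \ref{upper} gives
\begin{equation}\label{ggsupper}
\alpha_2(G_e)\leq\frac{\log(1+1/m)}{\log 4},\qquad\alpha_1(G_e)<\log_2\Big(1+\frac{1}{m}\Big).
\end{equation}

{\bf Proof of Proposition \ref{ggs}:} By (\ref{ggsupper}) and Proposition \ref{lower}, it is enough to verify (\ref{lift}) with $\Lambda=2$. For $z\in X$, put $b^{(z)}=a^{-z}ba^z$. The powers of $b^{(z)}$ lie in $S$ and fix $X$ pointwise, and the section of $b^{(z)}$ at $x$ is $b_{x-z}$.

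Let $k\in K$ and $x\in X$. Write $k$ as an alternating product of $2|k|+1$ powers of $a$ and of $b$. In this product, replace each $b^i$ by $(b^{(x)})^i$, and each $a^i$ by $(b^{(x-j)})^{i/e_j}$, the exponent being computed modulo $q$. The resulting element $\tilde k$ has length at most $2|k|+1$.

The section of $\tilde k$ at $x$ is $k$. Its section at $x-j$ lies in $B$, because $e_{q-j}=0$. All its other first-level sections lie in $A$. Hence $(\iota_xk)^{-1}\tilde k$ belongs to the finite set $G\cap(A\cup B)^X$, and so it has bounded length.
\hfill$\square$

\medskip
For $2\leq m\leq q-2$, the hypotheses of Proposition \ref{ggs} hold for any vector $(e_1,\ldots,e_m,0,\ldots,0)$ whose first $m$ entries are non-zero and sum to zero. So each of the values $\log(1+1/m)/\log 4$, $m\geq 2$, is the Hilbert compression exponent of a two-generator amenable torsion group. By (\ref{ggsupper}), the $L^1$-compression exponents of these groups also tend to $0$ as $m\rightarrow\infty$.

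\subsection{Cases left open}

We have not determined $\alpha_p$ for any of these groups when $p\neq 2$. In particular, we do not claim that the bound $3/4$ in Proposition \ref{grig} is optimal. For the Gupta--Sidki $5$-group, our results give $0.292<\alpha_1<0.527$. For the Gupta--Sidki $3$-group, the last hypothesis of Proposition \ref{ggs} fails, and we only obtain
$$0<\alpha_2\leq\frac{\log(3/2)}{\log 4}\qquad\mbox{and}\qquad\alpha_1<0.507.$$
Finally, the proof of Proposition \ref{descent} needs $K$ to have finite index. It therefore does not apply to groups that are only weakly branch, such as the Basilica group.

\section{Comparison with earlier bounds}

The standard upper bound for the compression of an amenable group is due to Austin, Naor and Peres.

\begin{Thm}(\cite{ANP}, see also \cite{NP})
Let $G$ be a finitely generated amenable group. If a symmetric, finitely supported random walk on $G$ satisfies $\Ex\,|W_t|=\Omega(t^{s})$, then $\alpha_2(G)\leq\frac{1}{2s}$.
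\end{Thm}

As $s\leq 1$, this bound is never below $1/2$, so it cannot yield Proposition \ref{ggs}. It tests an embedding on the elements that the walk typically reaches. Theorem \ref{main} tests it on elements of $K_n$, which are much longer than $W_t$ and yet are moved no further, up to a constant.

In the other direction, Gournay proved the following.

\begin{Thm}(\cite{Gou})
If the return probability of the simple random walk on $G$ at time $2t$ is at least $\exp(-O(t^\gamma))$, then $\alpha_2(G)\geq\frac{1-\gamma}{1+\gamma}$.
\end{Thm}

By the entropy estimate in Lemma \ref{speed}, this applies to spinal branch groups with $\gamma=2\beta-1$. For the Gupta--Sidki $5$-group it gives $\alpha_2\geq 0.11$, and the bound tends to $0$ as $q\rightarrow\infty$. The true exponent does not depend on $q\geq 5$.

Amenable groups with small or prescribed compression were constructed in \cite{Aus,BE,BZ}. Those constructions insert a chosen family of poorly embeddable finite graphs into the group. Here nothing is inserted: the exponent comes from two rates that are already present in the recursive definition of the group, namely $2$ for lengths and $r$ for energies.

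\end{document}
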